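\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\res}{\operatorname{Res}}
\newcommand{\disc}{\operatorname{disc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title[Irreducibility of Bernoulli polynomials and power sums]%
{Irreducibility of Bernoulli polynomials and power sums, and square divisors of Bernoulli numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bernoulli polynomials, power sums, irreducibility, Fourier series, Newton polygons}
\subjclass[2020]{Primary 11B68; Secondary 11R09, 12E05}

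\begin{document}

\begin{abstract}
We show that, for every large $n$, the Bernoulli polynomial $B_n(x)$ is irreducible over $\Q$ apart from its trivial linear factors, unless the numerator of the Bernoulli number $B_{2\lfloor n/2\rfloor}$ is divisible by a square larger than $\exp(n^{1/17})$. The Fourier series forces an additional factor to have a large constant term. Since $B_n(x)$ is even or odd up to one monomial, that term must essentially divide the lowest coefficient twice. The size of the square comes from the recent zero-free half-plane for Dedekind zeta functions.

For shifted power sums the method leaves no exception: for each rational $c\neq0,1$, the polynomial $1^k+2^k+\cdots+x^k-c$ is irreducible for all large odd~$k$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Bernoulli polynomials $B_n(x)$, which form the case $\lambda=1$ of the Apostol-Bernoulli family, are given by
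\begin{equation}
\label{eq:GF}
  \frac{ze^{xz}}{e^z-1}=\sum_{n=0}^\infty B_n(x)\,\frac{z^n}{n!},
  \qquad
  B_n(x)=\sum_{j=0}^n\binom nj B_j\,x^{n-j},
\end{equation}
where $B_j=B_j(0)$ are the Bernoulli numbers. The only nonzero Bernoulli number of odd index is $B_1=-\frac12$. Thus a single monomial keeps $B_n(x)$ from being even or odd:
\begin{equation}
\label{eq:parity}
  B_n(x)-(-1)^nB_n(-x)=-nx^{n-1}.
\end{equation}
For odd $n\ge3$ there are simple zeros at $0,\frac12,1$. Inkeri~\cite{In} proved that these are the only rational zeros, and that there are none when $n$ is even. We write $B_n^*(x)=B_n(x)$ for even $n$, and $B_n^*(x)=B_n(x)/\bigl(x(x-\frac12)(x-1)\bigr)$ for odd $n\ge3$.

It is an old conjecture that $B_n(x)$ is irreducible over $\Q$ for every even $n\ge2$ (see~\cite{PS} and the references there). The same question arises for $B_n^*(x)$ with $n$ odd, where Brillhart~\cite{Br} found that $x^2-x-1$ divides $B_{11}(x)$. Carlitz~\cite{Ca} and McCarthy~\cite{Mc} proved irreducibility for degrees of special shapes, such as $n=a(p-1)$ with $p$ an odd prime and $1\le a\le p$. Kimura~\cite{Ki} and Adelberg~\cite{Ad} gave lower bounds for the degree of an irreducible factor. These results all depend on the digits of $n$ in a prime base. It is also known that all zeros are simple~\cite{Br,Di2}. The analogous conjecture for the Legendre polynomials was recently proved by Deng~\cite{De}, by means of a differential identity special to that family.

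Our aim is a criterion that applies to every large degree, whatever its digits. Let $N_m$ be the numerator of $B_m$. We prove in Theorem~\ref{thm:bernoulli} that, for all large $n$,
\begin{equation}
\label{eq:main}
  B_n^*(x)\text{ is reducible}
  \ \Longrightarrow\
  N_{2\lfloor n/2\rfloor}\text{ has a square divisor larger than }\exp(n^{1/17}).
\end{equation}
No square divisors of anything like this size are expected to exist. However, we cannot exclude them, so \eqref{eq:main} is not a proof of the conjecture. It reduces the conjecture, in large degree and for both parities, to a weak statement about the integers~$N_m$.

The proof begins with the approximation of $B_n(z)$ in the complex plane by the first terms of its Fourier series. This is due to Dilcher~\cite{Di1}, and was extended to the Apostol-Bernoulli polynomials by Navas, Ruiz and Varona~\cite{NRV}. It implies that the zeros of small modulus are exponentially close to rational numbers. As a result, an irreducible factor $f$ of $B_n^*(x)$ other than the largest one has only large zeros, and so $f(0)$ is large. The new step is $p$-adic. If $p$ divides $f(0)$, then $f$ has a zero $\tau$ with $|\tau|_p<1$, and by \eqref{eq:parity} the polynomial $B_n(x)$ is extremely small at $-\tau$. The factor $f$ is too small to account for this, so its cofactor must, and $p$ enters the lowest coefficient a second time.

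One step, in Section~\ref{sec:small}, uses a theorem which is at present available in preprint form, namely the zero-free half-plane for Dedekind zeta functions~\cite{Liu}. Without it we still obtain that $B_n(x)$ is irreducible for every large even $n$ such that $B_n/n$ has a squarefree numerator (Corollary~\ref{cor:squarefree}).

For even $n$, the relation \eqref{eq:parity} survives the addition of a constant. In Section~\ref{sec:sums} we use this to treat the power sums $S_k(x)=1^k+\cdots+x^k$. The constant term of $S_k(x)-c$ is known, so no hypothesis on Bernoulli numbers is needed. We obtain the complete factorization of $S_k(x)-c$ for all large odd $k$ and all rational $c\ne0$ of height at most $\exp(k^{1/17})$.

\section{The Fourier series and the small zeros of $B_n(z)$}
\label{sec:fourier}

The \emph{height} of a rational number $c=u/w$, in lowest terms with $w\ge1$, is $\max(|u|,w)$. To handle both families at once, we let $H$ denote one of the following monic polynomials of degree $n$:
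\begin{enumerate}
\item[(I)] $H(x)=B_n(x)$, in which case we put $w=1$;
\item[(II)] $H(x)=B_n(x)-B_n-nc$, where $n$ is even and $c=u/w$ has height at most $\exp(n^{1/17})$.
\end{enumerate}
All statements about $H$ assume that $n$ exceeds an absolute constant, which we do not compute. Implied constants are absolute unless a subscript says otherwise, and $o(1)$ refers to $n\to\infty$. We write $L=\log n$.

We need the approximation of~\cite{Di1,NRV} on a disc whose radius grows with $n$, so we record it with an explicit constant. The argument is that of~\cite[Section~4]{NRV}.

\begin{lemma}
\label{lem:fourier}
For all $n\ge1$ and $z\in\C$,
$$
  \left|\frac{(2\pi i)^n}{n!}B_n(z)+e^{2\pi iz}+(-1)^ne^{-2\pi iz}\right|
  \le \frac{8\,e^{4\pi|z|}}{2^n}.
$$
\end{lemma}

\begin{proof}
Write $B_j/j!=-(2\pi i)^{-j}-(-2\pi i)^{-j}+\varepsilon_j$. For $j\ge2$, the Fourier series of $B_j(x)$ at $x=0$ reads $B_j/j!=-\sum_{l\ne0}(2\pi il)^{-j}$. Hence
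$$
  |\varepsilon_j|\le 2(4\pi)^{-j}\sum_{l\ge2}(2/l)^2\le 7(4\pi)^{-j}.
$$
The final bound also holds for $\varepsilon_0=3$ and $\varepsilon_1=-\frac12$. Substitute into
$$
  \frac{(2\pi i)^n}{n!}B_n(z)=(2\pi i)^n\sum_{j=0}^n\frac{B_{n-j}}{(n-j)!}\,\frac{z^j}{j!}.
$$
The terms $\varepsilon_{n-j}$ contribute at most $7\cdot2^{-n}e^{4\pi|z|}$. The other terms give the Taylor polynomial of order $n$ of $-e^{2\pi iz}-(-1)^ne^{-2\pi iz}$. Each of the two omitted tails is at most $\sum_{j>n}(2\pi|z|)^j/j!\le2^{-n-1}e^{4\pi|z|}$.
\end{proof}

\begin{prop}
\label{prop:zeros}
Every complex zero $\alpha$ of $H$ satisfies $|\alpha|<n$. If $|\alpha|\le n/100$, then $\alpha=j/4+O(e^{-n/4})$ for some $j\in\Z$.
\end{prop}

\begin{proof}
We have $|B_j|/j!\le2^{-j}$, so the coefficient of $x^{n-j}$ in $H$ has modulus at most $(n/2)^j$. This is also true of the constant term $-nc$ in case~(II). Thus the leading term exceeds the sum of all the others when $|x|\ge n$.

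Let $|\alpha|\le n/100$ and $\xi=e^{2\pi i\alpha}$. Note that $\log2-4\pi/100>\frac12$. In case~(I), Lemma~\ref{lem:fourier} gives $\xi+(-1)^n\xi^{-1}=O(e^{-n/2})$. In case~(II) we apply it at both $\alpha$ and $0$, and obtain $\xi+\xi^{-1}-2=O(e^{-n/2})$, because $(2\pi)^nn|c|/n!$ is negligible. Solving the quadratic equation shows in either case that $\xi$ is within $O(e^{-n/4})$ of a fourth root of unity.
\end{proof}

\section{The zeros of $B_n(x)$ at primes near $\sqrt n$}
\label{sec:large}

Let $v_p$ be the valuation on $\overline{\Q}_p$ with $v_p(p)=1$, and let $\Pi(t)=\prod_{p\le t}p$, so that $\Pi(t)\le4^t$. By the von Staudt-Clausen theorem, $pB_j$ is always $p$-integral. For odd $p$ it is congruent modulo $p$ to $-1$ if $j$ is a positive multiple of $p-1$, and to $0$ otherwise. In particular, the least common denominator $D$ of the coefficients of $H$ satisfies
\begin{equation}
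\label{eq:D}
  D\mid\operatorname{lcm}\bigl(w,\Pi(n+1)\bigr).
\end{equation}

Call a prime $p$ \emph{adapted} to $H$ if $p\nmid w$, $p^2>n+1$, and
$$
  n=ap+b,\qquad 0\le b<p,\qquad a+b\ge p.
$$
The use of such digit conditions to produce irreducible factors goes back to~\cite{Ca,Mc,Ki}. The distribution of the primes satisfying them was studied in~\cite{BLMS}.

\begin{lemma}
\label{lem:adapted}
Let $p$ be adapted to $H$. Then $H$ has an irreducible factor over $\Q_p$ of degree $(p-b)(p-1)$. Every integral zero of $H$ in $\overline{\Q}_p$ is congruent to a rational integer modulo the maximal ideal.
\end{lemma}

\begin{proof}
Since $n<p^2-1$, we have $a<p$ and $p\le a+b\le2p-3$. Hence $p-1\nmid n$, and $H(x)-B_n(x)$ is a $p$-integral constant. The von Staudt-Clausen theorem says that $pB_j\equiv\sum_{t=0}^{p-1}t^j\pmod p$. With $X=x^p-x$, it follows that modulo~$p$
$$
  pH(x)\equiv\sum_{t=0}^{p-1}(x+t)^n
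  \equiv\sum_{t=0}^{p-1}(X+x+t)^a(x+t)^b
  =\sum_{j=0}^a\binom ajX^{a-j}\sum_{t=0}^{p-1}(x+t)^{b+j}.
$$
For $0\le h\le2p-3$, the sum $\sum_t(x+t)^h$ is congruent to $-1$ if $h=p-1$, and to $0$ otherwise. Therefore
$$
  pH(x)\equiv-\binom a{p-1-b}(x^p-x)^r\pmod p,\qquad r=a+b-p+1,
$$
and the binomial coefficient is prime to $p$. This proves the second assertion. The leading coefficient of $pH$ is $p$, so the last side of its Newton polygon has height $1$ and length $n-pr=(p-b)(p-1)$. Such a side corresponds to an irreducible factor.
\end{proof}

To find adapted primes we use the equidistribution estimate of Matom\"aki, Radziwi{\l}{\l}, Shao, Tao and Ter\"av\"ainen~\cite[Section~1]{MRSTT}, in the following special case. Let $y=\sqrt n$, let $I\subseteq[y,2y]$ be an interval, and let $W$ be a smooth function of period~$1$. Then for every $A>0$,
\begin{equation}
\label{eq:equid}
  \sum_{p\in I}W(n/p)=\int_IW(n/t)\,\frac{dt}{\log t}
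  +O_A\bigl(\|W\|_{C^3}\,y\log^{-A}y\bigr).
\end{equation}

\begin{lemma}
\label{lem:primes}
Let $y=\sqrt n$.
\begin{enumerate}
\item[(a)] There is an adapted prime with $(p-b)(p-1)\ge n-n/L^2$.
\item[(b)] The interval $[1.01y,1.02y]$ contains at least $(0.009+o(1))\,y/\log y$ adapted primes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L^{-3}\le\eta\le\frac1{100}$ and $I=[(1+\eta)y,(1+2\eta)y]$. For $p\in I$ we have $p^2>n+1$ and $a>(1-4\eta)p-1$. Thus $p$ is adapted provided that $p\nmid w$ and $\{n/p\}=b/p\ge5\eta$. The condition $p\nmid w$ excludes only $O(n^{1/17})$ primes.

For $W\ge0$, the integral in \eqref{eq:equid} equals $(1+o(1))\frac{\eta y}{\log y}\int_0^1W$. Indeed, after the substitution $s=n/t$ it covers $\gg\eta y$ periods, and the weight varies by a factor $1+o(1)$ on each of them.

For (a), take $\eta=L^{-3}$. Choose $0\le W\le1$ supported in $[5\eta,6\eta]$ modulo~$1$, with $\int_0^1W\ge\eta/2$ and $\|W\|_{C^3}\ll L^9$. With $A=20$, we find $\gg y/L^7$ adapted primes in $I$ for which $b\le6\eta p$. Each of them satisfies $(p-b)(p-1)\ge(1-6\eta)n$.

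For (b), take $\eta=\frac1{100}$ and a fixed $0\le W\le1$ supported in $[0.05,1]$ modulo~$1$, with $\int_0^1W=0.9$.
\end{proof}

By Lemmas~\ref{lem:adapted} and~\ref{lem:primes}(a), $H$ has an irreducible factor $G$ over $\Q$ of degree at least $n-n/L^2$. A \emph{residual factor} of $H$ will mean a primitive irreducible polynomial $f\in\Z[x]$ of degree $d\ge2$ which divides $H/G$ in $\Q[x]$. Proving irreducibility apart from linear factors amounts to showing that there is no residual factor.

\begin{prop}
\label{prop:residual}
Let $f$ be a residual factor of $H$, of degree $d$ and with leading coefficient $\pm\ell$, where $\ell>0$. Then
$$
  d\le n/L^2,\qquad \ell\le4^{d+1}w,\qquad |f(0)|\ge(n/100)^d.
$$
\end{prop}

\begin{proof}
The first bound is clear. By Gauss's lemma, $\ell\mid D$. Suppose that $p\mid\ell$ and $p\nmid w$. Then $v_p(\ell)=1$ by \eqref{eq:D}, so the valuations of the nonintegral zeros of $f$ in $\overline{\Q}_p$ add up to $-1$. The coefficient of $x^{n-j}$ in $H$ has valuation at least $-1$, and is $p$-integral for $j<p-1$. Hence every zero of $H$ has valuation at least $-1/(p-1)$, and so $d\ge p-1$. It follows that $\ell\le w\,\Pi(d+1)$.

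Suppose that $f$ has a complex zero of modulus at most $n/100$, and let $j$ be as in Proposition~\ref{prop:zeros}. Since $f$ has no rational zero,
$$
  4^{-d}\le|f(j/4)|\ll\ell\,e^{-n/4}(2n)^{d-1}.
$$
By the first two bounds this gives $n\ll n/L$, which is false for large $n$. Thus every zero of $f$ has modulus greater than $n/100$, and the third bound follows.
\end{proof}

\section{Square divisors of the lowest coefficient}
\label{sec:square}

If an even polynomial has a factor $f(x)$ prime to $f(-x)$, then it also has the factor $f(x)f(-x)$, and $f(0)^2$ divides its constant term. The following lemma shows that most of this divisibility persists for a polynomial which is even only up to a high power of~$x$.

\begin{lemma}
\label{lem:square}
Let $P\in\Z[x]$ satisfy $P(0)\ne0$ and $P(x)\equiv P(-x)\pmod{x^M}$, where $M\ge2$. Let $f\in\Z[x]$ be a primitive nonconstant divisor of $P$, and suppose that
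$$
  R=\res\bigl(f(x),f(-x)\bigr)\quad\text{and}\quad\Delta=\disc f
$$
are nonzero. Then
\begin{equation}
\label{eq:T}
  f(0)^2\mid T\,P(0),\qquad\text{where}\quad
  T=\prod_pp^{\lfloor v_p(R\Delta)/(M-1)\rfloor}\le|R\Delta|^{1/(M-1)}.
\end{equation}
\end{lemma}

\begin{proof}
Write $P=fU$ with $U\in\Z[x]$. Fix a prime $p\mid f(0)$ and put $v=v_p$. Let $\tau$ run over the zeros of $f$ in $\overline{\Q}_p$ with $v(\tau)>0$, and let $\varphi(x)=\prod_\tau(x-\tau)$. As $f$ is primitive, $f=\varphi h$ in $\Z_p[x]$ with $h(0)$ a unit. Hence $v(f(0))=\sum_\tau v(\tau)$ and $v(f(-\tau))=v(\varphi(-\tau))$. Put
$$
  \delta(\tau)=v(\varphi(-\tau))+v(\varphi'(\tau))\ge0.
$$
In $\Z_p$, the resultant of $\varphi(x)$ and $\varphi(-x)$ divides $R$, and the discriminant of $\varphi$ divides $\Delta$. Therefore
\begin{equation}
\label{eq:delta}
  \sum_\tau\delta(\tau)\le v(R\Delta).
\end{equation}
Moreover, $P(-\tau)=P(-\tau)-P(\tau)$ has valuation at least $Mv(\tau)$. Dividing by $f(-\tau)$, we obtain
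\begin{equation}
\label{eq:U}
  v(U(-\tau))\ge Mv(\tau)-\delta(\tau)+v(\varphi'(\tau)).
\end{equation}

Call $\tau$ \emph{good} if $\delta(\tau)\le(M-1)v(\tau)$, and let $\psi(x)=\prod_{\tau\text{ good}}(x+\tau)$. Divide $U$ by the monic polynomial $\psi$, and express the remainder by Lagrange interpolation at the distinct points $-\tau$. Evaluating at $0$ gives
$$
  U(0)=\psi(0)\Biggl(V(0)+\sum_{\tau\text{ good}}\frac{U(-\tau)}{\tau\,\psi'(-\tau)}\Biggr),
$$
where the quotient $V$ has integral coefficients. For good $\tau$ we have $v(\psi'(-\tau))\le v(\varphi'(\tau))$, so \eqref{eq:U} shows that every term of the sum is integral. Thus
$$
  v(U(0))\ge v(\psi(0))=\sum_{\tau\text{ good}}v(\tau).
$$
By \eqref{eq:delta}, the valuations of the remaining $\tau$ add up to at most $v(R\Delta)/(M-1)$. Consequently
$$
  2v(f(0))-v(P(0))=v(f(0))-v(U(0))\le\frac{v(R\Delta)}{M-1}.
$$
The left side is an integer, and \eqref{eq:T} follows.
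\end{proof}

Let $e$ be the order of vanishing of $H$ at $0$. Thus $e=1$ in case~(I) with $n$ odd, $e=2$ in case~(II) with $c=0$, and $e=0$ otherwise. From now on
$$
  P(x)=D\,H(x)/x^e,\qquad M=n-1-e.
$$
The polynomial $P\in\Z[x]$ is primitive, and $P(0)\ne0$. Since $e\equiv n\pmod2$, the relation \eqref{eq:parity} becomes
\begin{equation}
\label{eq:almost-even}
  P(x)-P(-x)=-nD\,x^M.
\end{equation}
The next theorem is the source of all our irreducibility results.

\begin{theorem}
\label{thm:square}
Let $f$ be a residual factor of $H$ of degree $d$. Then \eqref{eq:T} holds, with $T\le2^d$. In particular, $f(0)$ has a divisor $q\ge(n/200)^d$ such that $q^2\mid P(0)$.
\end{theorem}

\begin{proof}
We have $\Delta\ne0$ because $f$ is irreducible. By \eqref{eq:almost-even}, a common zero of $f(x)$ and $f(-x)$ could only be $0$, so $R\ne0$ and Lemma~\ref{lem:square} applies. The zeros of $f$ have modulus less than $n$, whence
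\begin{equation}
\label{eq:size}
  \max(|R|,|\Delta|)\le\ell^{2d}(2n)^{d^2}.
\end{equation}
Proposition~\ref{prop:residual} now gives
$$
  \log T\le\frac{4d\log\ell+2d^2\log(2n)}{n-4}\ll\frac dL,
$$
so $T\le2^d$. For the last assertion, take $q=|f(0)|/\gcd(f(0),T)$.
\end{proof}

\section{Factors of small degree}
\label{sec:small}

Theorem~\ref{thm:square} becomes stronger as $d$ grows. To bound $d$ from below, we compare the number of zeros of $f$ modulo primes with the prime ideal theorem. This idea goes back to Kronecker, and was used for irreducibility problems by Breuillard and Varj\'u~\cite{BV}. The uniformity we need is provided by the following statement:
\begin{equation}
\label{eq:QRH}
  \text{for every number field $K$,\quad $\zeta_K(s)\ne0$\quad when $\Re s>\tfrac78$.}
\end{equation}
It is contained in the main theorem of Liu~\cite{Liu}, which extends OpenAI's theorem for Dirichlet $L$-functions~\cite{OAI}. The half-plane $\Re s>\frac{31}{32}$ had been obtained for all $K$ by Cureton and Thorner (see the introduction of~\cite{Liu}).

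\begin{prop}
\label{prop:small}
Every residual factor of $H$ has degree $d>n^{1/17}$.
\end{prop}

\begin{proof}
Suppose that $f$ is a residual factor with $d\le n^{1/17}$, and let $K$ be generated by a zero of $f$. The discriminant $\Delta$ of $f$ is the discriminant of an order of $K$, whether or not $f$ is monic. Hence, by \eqref{eq:size} and Proposition~\ref{prop:residual}, the discriminant $\Delta_K$ of $K$ satisfies
\begin{equation}
\label{eq:discK}
  \log|\Delta_K|\le\log|\ell\Delta|\ll d\,n^{1/17}L.
\end{equation}
Fix a smooth function $g\ge0$ with compact support in $(0,\infty)$, such that $g\ge1$ on $[1.01,1.02]$ and $\int_0^\infty g=0.011$. With $y=\sqrt n$, consider
$$
  \Psi=\sum_{\mathfrak a}\Lambda_K(\mathfrak a)\,g(\mathrm N\mathfrak a/y),
$$
where $\Lambda_K$ is the von Mangoldt function on the nonzero ideals of $K$.

Let $p\in[1.01y,1.02y]$ be an adapted prime which does not divide $\ell\Delta$. By Lemma~\ref{lem:adapted}, $f$ is a product of distinct linear factors modulo $p$, so $K$ has $d$ prime ideals of norm $p$. By \eqref{eq:discK}, the number of primes dividing $\ell\Delta$ is $o(y/\log y)$. Lemma~\ref{lem:primes}(b) therefore gives
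\begin{equation}
\label{eq:lower}
  \Psi\ge(0.009+o(1))\,dy.
\end{equation}

On the other hand, put $\mathcal L(t)=\log|\Delta_K|+d\log(|t|+2)$. By \cite[Lemmas~5.4 and~5.6]{LO}, there are $O(\mathcal L(t))$ nontrivial zeros $\rho$ of $\zeta_K$ with $|\Im\rho-t|\le1$, and at $s=0.88+it$ we have
$$
  \frac{\zeta_K'}{\zeta_K}(s)=-\frac1{s-1}+\sum_{|\Im\rho-t|\le1}\frac1{s-\rho}+O(\mathcal L(t)).
$$
By \eqref{eq:QRH} the right side is $O(\mathcal L(t))$. Let $\widetilde g$ be the Mellin transform of $g$, which is entire and decays rapidly in vertical strips. Moving the line of integration to $\Re s=0.88$, past the pole at $s=1$, we find
$$
  \Psi=-\frac1{2\pi i}\int_{\Re s=2}\frac{\zeta_K'}{\zeta_K}(s)\,\widetilde g(s)\,y^s\,ds
  =0.011\,y+O\bigl(y^{0.88}\,d\,n^{1/17}L\bigr).
$$
The error is $o(dy)$, because $y^{0.12}=n^{0.06}$ and $\frac1{17}<0.06$. This contradicts \eqref{eq:lower}, since $d\ge2$.
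\end{proof}

\begin{remark}
The value $\frac78$ affects only the exponent. With any fixed $\theta<1$ in its place, the same proofs give our results with $\frac1{17}$ replaced by a positive constant depending on~$\theta$.
\end{remark}

\section{Irreducibility of $B_n(x)$}
\label{sec:bernoulli}

In this section $H$ is of type~(I), or of type~(II) with $c=0$. Put $m=n-e$, which is even. Then $D$ is squarefree by \eqref{eq:D}, and the coefficient of $x^j$ in $P$ is
\begin{equation}
\label{eq:coeff}
  P_j=D\binom n{e+j}B_{m-j}.
\end{equation}
We wish to pass from square divisors of $P(0)$ to square divisors of $N_m$. The obstacle is that a prime might divide both $D$ and $N_m$ exactly once. The next lemma removes it.

\begin{lemma}
\label{lem:seidel}
Let $\nu\ge1$, and let $p\ge2\nu+3$ be prime. Then $B_j\not\equiv0\pmod p$ for some $j$ with $\nu<j\le2\nu$.
\end{lemma}

\begin{proof}
The numbers $B_0,\dots,B_{2\nu}$ are $p$-integral. We use the classical recurrence of von Ettingshausen and Seidel (see~\cite{Ka}),
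$$
  \sum_{j=0}^{\nu}\binom{\nu+1}j(\nu+j+1)B_{\nu+j}=0.
$$
If $B_{\nu+1},\dots,B_{2\nu}$ all vanish modulo $p$, then so does $B_\nu$. Thus a failure of the lemma for $\nu\ge2$ gives a failure for $\nu-1$ with the same $p$. The lemma holds for $\nu=1$, as $B_2=\frac16$.
\end{proof}

\begin{prop}
\label{prop:numerator}
Let $f$ be a residual factor of $H$ of degree $d$, let $T$ be as in \eqref{eq:T}, and put $E=T\,n(n-1)\,\Pi(2d+2)$.
\begin{enumerate}
\item[(a)] If $p\mid f(0)$ and $p\nmid E$, then $p^2\mid N_m$.
\item[(b)] If $Q^2$ is the largest square dividing $N_m$, then $f(0)\mid Q^2E^3$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We keep the notation of the proof of Lemma~\ref{lem:square}. By \eqref{eq:T} and \eqref{eq:coeff},
$$
  2\le2v(f(0))\le v(P(0))=v(D)+v(B_m).
$$
Suppose that $p^2\nmid N_m$. Then $v(D)=v(B_m)=v(f(0))=v(U(0))=1$. Hence $\varphi$ is an Eisenstein polynomial, of degree $\nu\le d$ say. Its zeros $\tau$ are conjugate, with $v(\tau)=1/\nu$ and $v(\varphi'(\tau))\ge(\nu-1)/\nu$. As $p\nmid T$, the inequality \eqref{eq:delta} gives $\delta(\tau)<(M-1)/\nu$. Then \eqref{eq:U} gives $v(U(-\tau))>1$.

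Let $x^\mu$ be the lowest power of $x$ whose coefficient in the primitive polynomial $U$ is prime to $p$. If $\mu\ne\nu$, then $v(U(-\tau))=\min(1,\mu/\nu)\le1$. Hence $\mu=\nu$. Thus $f$ and $U$ both vanish modulo $p$ to order exactly $\nu$ at $x=0$. Multiplying them, we get
\begin{equation}
\label{eq:pattern}
  p^2\mid P_j\quad(0\le j<\nu),\qquad p\nmid P_{2\nu}.
\end{equation}

Since $p\mid D$, the second condition in \eqref{eq:pattern} implies that $p-1\mid m-2\nu$ and $p\nmid\binom n{e+2\nu}$. We have $p>2d+2\ge e+2\nu$, so $p$ divides none of $n,n-1,\dots,m-2\nu+1$. The first condition in \eqref{eq:pattern} now shows that $B_{m-j}/(m-j)\equiv0\pmod p$ for $0\le j<\nu$. For even $j$ in this range we have $2\le2\nu-j\le p-3$, and Kummer's congruence gives
$$
  \frac{B_{2\nu-j}}{2\nu-j}\equiv\frac{B_{m-j}}{m-j}\equiv0\pmod p.
$$
The Bernoulli numbers of odd index greater than $1$ are zero, so this contradicts Lemma~\ref{lem:seidel}.

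(b) For every prime $p$, \eqref{eq:T} and \eqref{eq:coeff} give
$$
  v_p(Q^2)\ge v_p(N_m)-1\ge2v_p(f(0))-v_p(E)-2.
$$
This is at least $v_p(f(0))-3v_p(E)$ if $p\mid E$ or $v_p(f(0))\ge2$. The remaining primes dividing $f(0)$ are covered by~(a).
\end{proof}

\begin{theorem}
\label{thm:bernoulli}
There is an absolute constant $n_0$ with the following property. If $n\ge n_0$, and the numerator of $B_{2\lfloor n/2\rfloor}$ is not divisible by any square larger than $\exp(n^{1/17})$, then $B_n^*(x)$ is irreducible over~$\Q$.
\end{theorem}

\begin{proof}
Take $H=B_n(x)$, so that $m=2\lfloor n/2\rfloor$. By Inkeri's theorem, $B_n^*(x)$ has no linear factor. If it is reducible, then $H$ has a residual factor $f$, whose degree satisfies $d>n^{1/17}$ by Proposition~\ref{prop:small}. Theorem~\ref{thm:square} gives $E\le16\cdot32^dn^2$. By Propositions~\ref{prop:residual} and~\ref{prop:numerator}(b),
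\begin{equation}
\label{eq:Q}
  Q^2\ge\frac{(n/100)^d}{(16\cdot32^dn^2)^3}\ge n^{d/2}>\exp(n^{1/17}),
\end{equation}
contrary to the hypothesis.
\end{proof}

The following consequence of Theorem~\ref{thm:square} and Proposition~\ref{prop:numerator} does not depend on \eqref{eq:QRH}.

\begin{corollary}
\label{cor:squarefree}
If $n$ is even and sufficiently large, and the numerator of $B_n/n$ is squarefree, then $B_n(x)$ is irreducible over~$\Q$.
\end{corollary}

\begin{proof}
Otherwise there is a residual factor $f$. Let $q$ be as in Theorem~\ref{thm:square}. By Proposition~\ref{prop:numerator}(a), every prime factor of $q$ divides $nT\,\Pi(2d+2)$. Here we may omit the factor $n-1$ of $E$, because the proof of (a) used it only to ensure that $p\nmid\binom ne$, and now $e=0$.

Since $q^2\mid DB_n$, we have $2v_p(q)\le2+v_p(n)$ for every $p$. Thus $v_p(q)\le v_p(n)$ if $p\mid n$, and $v_p(q)\le1$ otherwise. It follows that
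$$
  (n/200)^d\le q\le nT\,\Pi(2d+2)\le16\cdot32^d\,n,
$$
which is impossible for $d\ge2$ and large $n$.
\end{proof}

\begin{remark}
The numerators of $B_m/m$ are not always squarefree. For instance, $103^2\mid N_{228}$ and $37^2\mid N_{284}$; see~\cite{Ke} for a study of such divisors. A fixed square has no effect on the hypothesis of Theorem~\ref{thm:bernoulli} once $n$ is large. Heuristically, a large square $Q^2$ prime to $m$ should divide $N_m$ with probability about $Q^{-2}$, which predicts that the hypothesis fails for only finitely many $n$. We have no proof of this.
\end{remark}

\begin{example}
The factor $x^2-x-1$ divides both $B_{11}(x)$ and $B_{10}(x)-B_{10}$. Its constant term is $-1$, so Lemma~\ref{lem:square} places no restriction on it. In large degree, factors like this one are ruled out by the Fourier approximation, through Proposition~\ref{prop:residual}.
\end{example}

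\section{The power sums}
\label{sec:sums}

For $k\ge1$, let $S_k(x)$ be the polynomial whose value at each positive integer $x$ is $1^k+\cdots+x^k$. With $n=k+1$, the identities $B_n(x+1)-B_n(x)=nx^{n-1}$ and \eqref{eq:parity} give
\begin{equation}
\label{eq:Sk}
  S_k(x)=\frac{B_n(x+1)-B_n}{n}=\frac{(-1)^nB_n(-x)-B_n}{n}.
\end{equation}
Thus $S_k(x)=-H(-x)/n$ with $H$ of type~(I) when $k$ is even, and $S_k(x)-c=H(-x)/n$ with $H$ of type~(II) when $k$ is odd. It remains to find the linear factors in the second case.

\begin{lemma}
\label{lem:linear}
Let $H$ be of type \textup{(II)}. The product of its monic linear factors over $\Q$, with multiplicities, is $x^2(x-1)^2$ if $c=0$, is $(x+1)(x-2)$ if $c=1$, and is $1$ otherwise.
\end{lemma}

\begin{proof}
Let $\alpha$ be a rational zero, and suppose that $v_p(\alpha)\le-1$ for some $p$. In $B_n(x)-B_n$ the coefficient of $x^{n-1}$ is the integer $-n/2$, and all coefficients have valuation at least $-1$. The leading term therefore dominates at $\alpha$, and $v_p(nc)=nv_p(\alpha)\le-n$. This gives $w\ge2^n$, which is false. Hence $\alpha\in\Z$.

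As $H(1-x)=H(x)$, the integer zeros come in pairs $\{-a,a+1\}$, where $a\ge0$ and $S_k(a)=c$. For $a\ge2$ we have $S_k(a)>2^k>|c|$, so $a=c=0$ or $a=c=1$. The multiplicities follow from $H'(0)=0$, $H''(0)=n(n-1)B_{n-2}\ne0$ and $H'(2)=nB_{n-1}(2)=n(n-1)$.
\end{proof}

\begin{theorem}
\label{thm:sums}
There is an absolute constant $k_0$ such that the following statements hold for $k\ge k_0$.
\begin{enumerate}
\item[(a)] If $k$ is odd, then $S_k(x)-c$ is irreducible over $\Q$ for every rational $c\ne0,1$ of height at most $\exp(k^{1/17})$. So is
$$
  \frac{S_k(x)-1}{(x-1)(x+2)}.
$$
\item[(b)] Suppose that the numerator of $B_{2\lfloor k/2\rfloor}$ is not divisible by any square larger than $\exp(k^{1/17})$. Then
$$
  \frac{S_k(x)}{x^2(x+1)^2}\quad(k\text{ odd}),
  \qquad
  \frac{S_k(x)}{x(x+1)(2x+1)}\quad(k\text{ even})
$$
is irreducible over $\Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
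(a) Let $H$ be of type~(II) with $c=u/w\ne0$. By Lemma~\ref{lem:linear}, it suffices to show that $H$ has no residual factor. Suppose that it has one, of degree $d$, and let $q$ be as in Theorem~\ref{thm:square}. By \eqref{eq:D}, the integer $P(0)=-Dnc$ divides $nu\,\Pi(n+1)$. Since $q^2\mid P(0)$ and $\Pi(n+1)$ is squarefree, $q$ divides $nu$. Therefore
\begin{equation}
\label{eq:last}
  (n/200)^d\le n|u|\le n\exp(n^{1/17}).
\end{equation}
This contradicts Proposition~\ref{prop:small}.

(b) For even $k$ this follows from Theorem~\ref{thm:bernoulli} and \eqref{eq:Sk}. For odd $k$, let $H$ be of type~(II) with $c=0$, so that $m=k-1$. A residual factor would again give \eqref{eq:Q}, so there is none, and Lemma~\ref{lem:linear} completes the proof.
\end{proof}

\begin{remark}
If $|u|<n/40000$, the first inequality in \eqref{eq:last} already fails for every $d\ge2$. In particular, for each fixed $c\ne0$, the factorization in Theorem~\ref{thm:sums}(a) holds for all large odd $k$ without any appeal to \eqref{eq:QRH}.
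\end{remark}

\begin{example}
Some restriction on $c$ is necessary. For odd $k\ge3$, Faulhaber's formula expresses $S_k(x)$ as $X^2F(X)$, where $X=x(x+1)$ and $F\in\Q[X]$. If $c=N^2F(N)$ for an integer $N$, then $x^2+x-N$ divides $S_k(x)-c$. The square of the constant term of this factor is visible in $c$, as Lemma~\ref{lem:square} would lead one to expect.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ad}
A. Adelberg,
On the degrees of irreducible factors of higher order Bernoulli polynomials,
\textit{Acta Arith.} \textbf{62} (1992), 329--342.

\bibitem{BLMS}
O. Bordell\`es, F. Luca, P. Moree and I. E. Shparlinski,
Denominators of Bernoulli polynomials,
\textit{Mathematika} \textbf{64} (2018), 519--541.

\bibitem{BV}
E. Breuillard and P. P. Varj\'u,
Irreducibility of random polynomials of large degree,
\textit{Acta Math.} \textbf{223} (2019), 195--249.

\bibitem{Br}
J. Brillhart,
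On the Euler and Bernoulli polynomials,
\textit{J. Reine Angew. Math.} \textbf{234} (1969), 45--64.

\bibitem{Ca}
L. Carlitz,
Note on irreducibility of the Bernoulli and Euler polynomials,
\textit{Duke Math. J.} \textbf{19} (1952), 475--481.

\bibitem{De}
Z. Deng,
A proof of the irreducibility conjecture for Legendre polynomials,
preprint, arXiv:2609.22336 (2026).

\bibitem{Di1}
K. Dilcher,
Asymptotic behaviour of Bernoulli, Euler, and generalized Bernoulli polynomials,
\textit{J. Approx. Theory} \textbf{49} (1987), 321--330.

\bibitem{Di2}
K. Dilcher,
On multiple zeros of Bernoulli polynomials,
\textit{Acta Arith.} \textbf{134} (2008), 149--155.

\bibitem{In}
K. Inkeri,
The real roots of Bernoulli polynomials,
\textit{Ann. Univ. Turku. Ser. A I} \textbf{37} (1959).

\bibitem{Ka}
M. Kaneko,
A recurrence formula for the Bernoulli numbers,
\textit{Proc. Japan Acad. Ser. A Math. Sci.} \textbf{71} (1995), 192--193.

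\bibitem{Ke}
B. C. Kellner,
On irregular prime power divisors of the Bernoulli numbers,
\textit{Math. Comp.} \textbf{76} (2007), 405--441.

\bibitem{Ki}
N. Kimura,
On the degree of an irreducible factor of the Bernoulli polynomials,
\textit{Acta Arith.} \textbf{50} (1988), 243--249.

\bibitem{LO}
J. C. Lagarias and A. M. Odlyzko,
Effective versions of the Chebotarev density theorem,
in \textit{Algebraic Number Fields} (A. Fr\"ohlich, ed.),
Academic Press, London, 1977, 409--464.

\bibitem{Liu}
B. Liu,
Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis,
preprint, arXiv:2610.26835 (2026).

\bibitem{MRSTT}
K. Matom\"aki, M. Radziwi{\l}{\l}, X. Shao, T. Tao and J. Ter\"av\"ainen,
Singmaster's conjecture in the interior of Pascal's triangle,
\textit{Q. J. Math.} \textbf{73} (2022), 1137--1177.

\bibitem{Mc}
P. J. McCarthy,
Irreducibility of certain Bernoulli polynomials,
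\textit{Amer. Math. Monthly} \textbf{68} (1961), 352--353.

\bibitem{NRV}
L. M. Navas, F. J. Ruiz and J. L. Varona,
Asymptotic estimates for Apostol-Bernoulli and Apostol-Euler polynomials,
\textit{Math. Comp.} \textbf{81} (2012), 1707--1722.

\bibitem{OAI}
OpenAI,
The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$,
preprint, \texttt{github.com/openai/math} (2026).

\bibitem{PS}
V. Patel and S. Siksek,
On powers that are sums of consecutive like powers,
\textit{Res. Number Theory} \textbf{3} (2017); arXiv:1607.08418.

\end{thebibliography}
\end{document}
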